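\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\kk}{\Bbbk}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cok}{\operatorname{cok}}
\newcommand{\pr}{\operatorname{pr}}

\title[Symmetries of exotic spheres and higher real $K$-theory]{Symmetries of exotic spheres via higher real $K$-theory: a Lawson--Yau theorem at odd primes}
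\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Lawson--Yau and Hitchin, a homotopy sphere detected by real $K$-theory admits no effective action of a compact connected Lie group whose Weyl group has even order. We prove an analogue at each prime $p\geq5$. If an even-dimensional homotopy sphere is detected by the higher real $K$-theory $EO_{p-1}$ in filtration at most $4p-6$, then every compact connected Lie group acting effectively on it has Weyl group of order prime to $p$. This is sharp: the exotic sphere representing $\beta_1^p$ admits actions of $Sp(p-1)$ and $SO(2p-1)$, but not of $SU(p)$. For $p\geq127$ this determines all the compact simple Lie algebras that act on it. We also find exotic $n$-spheres which bound no parallelizable manifold and have degree of symmetry greater than $n^{3/4}$.
\end{abstract}

\maketitle
\tableofcontents

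\section{Introduction}

Every compact Lie group acts effectively on the standard sphere $S^n$ once $n$ is large. The \emph{degree of symmetry} of $S^n$, the largest dimension of a compact Lie group acting smoothly and effectively, is $n(n+1)/2$. The exotic spheres that bound parallelizable manifolds also have large symmetry groups, which are visible in their Brieskorn models.

The remaining exotic spheres are called \emph{very exotic}, and they are much less symmetric. Continuing work of the Hsiangs \cite{HH69}, Straume \cite{Str94} bounded their degree of symmetry by roughly $3n/2$. Actions of circles, of $Sp(1)$ and of cyclic groups have been constructed on various families \cite{Bre67,Sch73,BQ23,BaQ26,KQW26}. One obstruction stands out for its simplicity. If $\Sigma$ has nonzero $\alpha$-invariant in $\pi_*KO$, then no nonabelian compact connected Lie group acts effectively on $\Sigma$ \cite{LY74,Hit74}. The proof goes through positive scalar curvature, so it says nothing about spheres of odd order.

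The class of a very exotic sphere in the stable stems has a position in the chromatic filtration. Botvinnik and Quigley \cite{BQ23} asked how that position is reflected in the symmetries of the sphere, and they proposed studying actions of $SO(r)$, $SU(r)$ and $Sp(r)$. This suggests the following.

\begin{question*}
Which compact connected Lie groups act on a given very exotic sphere, and how does the answer depend on the chromatic height at which the sphere is detected?
\end{question*}

In this work, we answer this question for the classical simple groups and a family of spheres of unbounded height. A compact connected Lie group is nonabelian exactly when its Weyl group has even order, and $KO$ is the case $p=2$ of the Hopkins--Miller spectrum $EO_{p-1}$ of height $p-1$. We show that in this form the theorem of Lawson--Yau and Hitchin has an analogue at every prime $p\geq 5$, and that the analogue is sharp.

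We describe the homotopical input in Section \ref{SS:Homotopy} and the geometric results in Section \ref{SS:Geometry}. Throughout, $p\geq5$ is a prime and $EO=EO_{p-1}$.

\subsection{Homotopy theory}\label{SS:Homotopy}

Let $n>0$ be even. We call $x\in\pi_n^s$ \emph{shallow} if its image in $\pi_nEO$ is nonzero and has filtration at most $4p-6$ in the homotopy fixed point spectral sequence. The basic examples are the powers $\beta_1^k$ with $1\leq k\leq 2p-3$. Here $\beta_1\in\pi^s_{2p^2-2p-2}$ is the first $p$-primary element of the cokernel of $J$.

An $n$-dimensional real representation $V$ of a compact Lie group $H$ has a Thom spectrum $BH^V$ with bottom cell $S^n$. We say that $x$ \emph{extends over $BH^V$} if it is the restriction to the bottom cell of a map $BH^V\to\Sph$.

\begin{thmx}\label{MT:Homotopy}
A shallow class $x\in\pi_n^s$ does not extend over $BSU(p)^V$ for any nontrivial $n$-dimensional representation $V$ of $SU(p)$.
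\end{thmx}

The proof plays two groups of order $p$ against each other. One lies in the Weyl group of $SU(p)$, and the other lies in the Morava stabilizer group. We let them act diagonally on the Lubin--Tate cohomology of the classifying space of a maximal torus. Modulo transfers, a power series ring in one variable remains, and an Adams operation acts on it with no nonconstant invariants.

\subsection{Geometry}\label{SS:Geometry}

For even $n\geq6$, the $p$-primary part of the group $\Theta_n$ of homotopy spheres is the $p$-primary part of $\pi_n^s$ \cite{KM63}. So an $n$-dimensional homotopy sphere has a $p$-primary class $x\in\pi_n^s$, and each such $x$ is the class of a unique homotopy sphere $\Sigma(x)$ of $p$-power order. It is very exotic if $x\neq0$. Our main theorem is the following.

\begin{thmx}\label{MT:LY}
Let $\Sigma$ be an even-dimensional homotopy sphere whose $p$-primary class is shallow. If a compact connected Lie group $G$ acts smoothly and effectively on $\Sigma$, then $p$ does not divide the order of the Weyl group of $G$.
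\end{thmx}

No assumption is made on the fixed points or orbit types of the action. In the other direction, we construct actions of the largest classical groups that Theorem \ref{MT:LY} allows.

\begin{thmx}\label{MT:Exist}
Let $G$ be a product of $t\geq1$ groups, each of which is $Sp(p-1)$ or $SO(2p-1)$. Let $y\in\pi_d^s$, where $d$ is even and $d\geq t(2p^2-2p-2)$. Then $\Sigma(\beta_1^{t(p-1)}y)$ admits an effective smooth $G$-action which is topologically equivalent to a linear action.
\end{thmx}

The two theorems meet exactly.

\begin{thmx}\label{MT:App}
The following statements hold:
\begin{enumerate}
\item Let $p\leq k\leq 2p-3$, and let $\mathfrak g$ be a compact simple Lie algebra. Assume that $\mathfrak g$ is classical or that $p\geq127$. Then some compact connected group with Lie algebra $\mathfrak g$ acts smoothly and effectively on $\Sigma(\beta_1^k)$ if and only if $p$ does not divide the order of the Weyl group of $\mathfrak g$.
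\item For every $p\geq5$ and $p\leq k\leq 2p-3$, the largest rank of a compact simple Lie group acting smoothly and effectively on $\Sigma(\beta_1^k)$ is $p-1$, the height of $EO$.
\item The very exotic sphere $\Sigma(\beta_1^{p(p-2)})$ admits an effective smooth action of $Sp(p-1)^{p-2}$. If $n$ is the dimension of this sphere, then as $p\to\infty$ the group has dimension $(2^{1/4}+o(1))n^{3/4}$ and rank $(1+o(1))\sqrt{n/2}$.
\end{enumerate}
\end{thmx}

We know of no earlier examples of very exotic spheres whose degree of symmetry grows like a power of the dimension.

\subsubsection{Relation to earlier work}
Obstructing an action by extending a normal invariant over a Thom space is an idea of Schultz, who applied it to $C_p$-actions on $\Sigma(\beta_1)$; see \cite{Sch74}. Kuhn, Quigley and Wang \cite{KQW26} recently developed it systematically for $C_p$. Our existence proof rests on a construction of Bredon \cite{Bre67}. The $EO$-cohomology of projective spaces was applied to free actions in \cite{BaQ26,BB26}. Lemma \ref{Lem:Sparse} adapts the argument of Bhattacharya and Chatham \cite{BC22} for the $EO$-orientability of $p$ copies of a line bundle. Hahn, Senger and Wilson \cite{HSW23} use $C_p$-spaces like those of Section \ref{SS:Weyl} as odd-primary analogues of Real projective space. The new ingredient is Proposition \ref{Prop:Weyl}.

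\subsubsection{What remains open}
We do not settle the question of the Hsiangs and Schultz \cite{Sch85} whether every exotic sphere admits a nontrivial circle action. Our obstruction uses the Weyl group in an essential way and gives nothing for tori. There is also a gap between Theorem \ref{MT:App}(3) and Straume's upper bound.

\begin{problem}
Can the degree of symmetry of very exotic $n$-spheres grow linearly in $n$?
\end{problem}

\subsection{Linear outline}
In Section \ref{Sec:EO}, we study classes that extend over Thom spectra, first for a circle and then for an extension of the maximal torus of $SU(p)$ by $C_p$. In Section \ref{Sec:Actions}, we pass between smooth actions and stable cohomotopy. We prove Theorems \ref{MT:Homotopy} and \ref{MT:LY} in Section \ref{Sec:Main}, and Theorems \ref{MT:Exist} and \ref{MT:App} in Section \ref{Sec:App}.

\subsection{Conventions}
\begin{enumerate}
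\item Spectra and stable homotopy groups are localized at $p$. We write $\Sph$ for the sphere spectrum and $F(-,-)$ for function spectra.
\item We put $q=2p-2$ and $b=|\beta_1|=pq-2$. We use that $\pi_i^s=0$ for even $i$ with $0<i<b$, and that $\pi_b^s=\Z/p\{\beta_1\}$ \cite{Rav86}.
\item Group actions on spectra are Borel actions. If $C$ acts on $M$, then $\bar\pi_*M$ denotes the cokernel of the transfer $\pi_*M\to\pi_*M^{hC}$. By Frobenius reciprocity, equivariant pairings induce pairings on $\bar\pi_*$.
\item We write $\lambda$ for the standard representation of $U(1)$.
\end{enumerate}

\section{Thom spectra and higher real $K$-theory}\label{Sec:EO}

\subsection{The Hopkins--Miller computation}
Let $E$ be the Lubin--Tate theory of the Honda formal group of height $p-1$ over $\kk=\F_{p^{p-1}}$, and let $\m\subset E_0$ be the maximal ideal. The automorphism group of the formal group acts on $E$ by $\mathbb E_\infty$-ring maps \cite{GH04}. It contains a subgroup $C=\langle\gamma\rangle$ of order $p$, which lies in a maximal finite subgroup $\Gamma$ of order $p(p-1)^2$. We set $EO=E^{h\Gamma}$. The map $\pi_*EO\to\pi_*E^{hC}$ is injective, since $[\Gamma:C]$ is prime to $p$. We write $\psi$ for the central automorphism $[1+p]$.

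The element $\gamma-1$ has valuation $1/(p-1)$, so it is a uniformizer of the endomorphism ring of the formal group. Hence $\gamma$ acts on $E^0(\CP^\infty)/\m=\kk[[z]]$ through an automorphism of the formal group of the form
\begin{equation}\label{Eqn:g}
g(z)=z+cz^p+(\text{higher terms}),\qquad c\neq0.
\end{equation}

\begin{theorem}[{Hopkins--Miller; see \cite[\S2]{Nav10} and \cite[\S2]{HMS17}}]\label{Thm:HM}
\
\begin{enumerate}
\item We have $\hat H^*(\Gamma;E_*)=\kk[\alpha,\beta^{\pm1},\Delta^{\pm1}]/(\alpha^2)$. The generators have bidegrees $(1,q)$, $(2,pq)$ and $(0,p(p-1)q)$, and $\alpha$ and $\beta$ detect $\alpha_1$ and $\beta_1$.
\item Up to units, the differentials in the homotopy fixed point spectral sequence for $EO$ are generated by $d_{2p-1}(\Delta)=\alpha\beta^{p-1}$ and $d_{2(p-1)^2+1}(\alpha\Delta^{p-1})=\beta^{(p-1)^2+1}$. In particular, no nonzero class of even stem and filtration at most $2(p-1)^2$ is a boundary.
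\item The groups $\hat H^s(C;E_t)$ are finite, and the spectral sequence for $E^{hC}$ has a horizontal vanishing line on a finite page. In particular, each $\bar\pi_nE$ is finite.
\end{enumerate}
\end{theorem}

Thus $\beta_1^k$ is nonzero in $\pi_*EO$, of filtration $2k$, for $k\leq(p-1)^2$.

\begin{lemma}\label{Lem:Shallow}
If $x\in\pi_n^s$ is shallow, then its filtration is $2k$ with $1\leq k\leq 2p-3$, and $\beta_1x$ is nonzero in $\pi_*EO$ of filtration exactly $2k+2$. Moreover, $x\neq0$ in $\bar\pi_nE$.
\end{lemma}

\begin{proof}
The filtration is even because $n$ is even, and it is positive because $x$ is torsion. Since $2k+2\leq2(p-1)^2$, the claim about $\beta_1x$ follows from Theorem \ref{Thm:HM}. As $\beta_1$ maps to zero in $\pi_*E$, it annihilates all transfers. So $x$ is not a transfer.
\end{proof}

\begin{definition}\label{Def:delta}
Let $\hat x:BH^V\to\Sph$ be a map and let $\iota:C\to H$ be a homomorphism. The restriction of $\hat x$ to $BC^{\iota^*V}$ is the same as a $C$-map $S^{\iota^*V}\to\Sph$. Composing with the unit $\Sph\to E$ gives a class
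\[
\delta_\iota(\hat x)\in\bar\pi_0F(S^{\iota^*V},E).
\]
\end{definition}

If $\hat x$ extends $x$ and $\iota$ is trivial, then $\delta_\iota(\hat x)$ is the class of $x$ in $\bar\pi_nE$. We will show that $\delta_\iota(\hat x)$ vanishes for certain nontrivial $\iota$, and that this forces $x$ to vanish in $\bar\pi_nE$. We begin with the second step.

\subsection{Circles}\label{SS:Circles}
Let $S$ be a circle group, and let $V=\R^{n-2d}\oplus\lambda^{a_1}\oplus\dots\oplus\lambda^{a_d}$ with $n$ even. Set
\[
w(V)=a_1^{p-1}+\dots+a_d^{p-1}\in\F_p.
\]
This is the reduction modulo $p$ of half the codimension of the subspace fixed by the subgroup of order $p$. Let $X$ be the $p$-completion of $\Sigma^{-n}BS^V$. A \emph{sparse summand} of $X$ is a wedge summand whose mod $p$ homology is the part of $H_*(X;\F_p)$ in degrees divisible by $q$.

\begin{lemma}\label{Lem:Sparse}
The spectrum $X$ has a sparse summand. For any sparse summand $X_0$, the following hold:
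\begin{enumerate}
\item The operation $P^1:H^{iq}(X_0;\F_p)\to H^{(i+1)q}(X_0;\F_p)$ is nonzero if and only if $i\neq w(V)$ in $\F_p$.
\item If $w(V)=0$ and $Y=X_0/S^0$, then $\pi_*F(Y,E)^{hC}$ is concentrated in even degrees and consists of transfers.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u>0$ be a primitive root modulo $p$. The $u$-th power maps of $S$ and of the lines $\lambda^{a_i}$ induce a self-map of $BS^V$. After dividing by $u^d$ we get $\theta:X\to X$, which acts on $H_{2j}$ by $u^j$. The $p$-completed telescopes of $\prod_{a=2}^{p-1}(\theta-a)$ and of $\theta-1$ split $X$, and the first is a sparse summand. Part (1) follows from the formula $P^1(z^jU)=(w(V)+j)z^{j+p-1}U$, where $U$ is the Thom class and $z$ generates $H^2(BS;\F_p)$.

For (2), write $E^0(X)/\m=\kk[[z]]\,U$. By \eqref{Eqn:g},
\[
\frac{\gamma U}{U}=\prod_i\frac{g([a_i](z))}{[a_i](z)}=1+c\,w(V)z^{p-1}+(\text{higher terms}).
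\]
When $w(V)=0$, it follows that $(\gamma-1)(z^jU)=cj\,z^{j+p-1}U+(\text{higher terms})$. The summand $E^0(Y)$ has a topological basis $b_1,b_2,\dots$, where $b_i$ has leading term $z^{i(p-1)}U$. Therefore
\[
(\gamma-1)b_i\equiv-ci\,b_{i+1}\pmod{\m,\ b_{i+2},\ b_{i+3},\dots}.
\]
By Nakayama's lemma, the elements $\gamma^lb_{pj+1}$ with $0\leq l<p$ form a basis of the subquotient spanned by $b_{pj+1},\dots,b_{pj+p}$. So $E^*(Y)=\bigoplus_{l=0}^{p-1}\gamma^lM$, where $M=\prod_jE^*b_{pj+1}$. This is an induced $C$-module concentrated in even degrees. Its higher cohomology vanishes and its invariants are traces, which proves (2).
\end{proof}

\begin{proposition}\label{Prop:Twist}
If a shallow class $x$ extends over $BS^V$, then $w(V)\in\{0,1\}$.
\end{proposition}

\begin{proof}
Suppose not. By Lemma \ref{Lem:Sparse}(1), the $2q$-skeleton of a sparse summand is a complex $Z=S^0\cup e^q\cup e^{2q}$ in which each cell is attached to the previous one by a unit multiple of $\alpha_1$. The extension of $x$ gives a class $\hat x\in\pi_nF(Z,E)^{h\Gamma}$ that restricts to $x$. Let $2k$ be the filtration of $x$. We claim that
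\begin{equation}\label{Eqn:Vanish}
\hat H^{2j}(\Gamma;\pi_{n+2j}F(Z,E))=0\qquad\text{for }0\leq j\leq k.
\end{equation}

Filter $Z$ by its cells. In the resulting spectral sequence for Tate cohomology, the first differential is multiplication by $\alpha$, up to units. This is injective on classes of even cohomological degree. So the group in \eqref{Eqn:Vanish} is a quotient of the contribution $\hat H^{2j}(\Gamma;E_{n+2j+2q})$ of the top cell.

If that contribution is nonzero, then $n+2q\equiv jb$ modulo $p(p-1)q$, by Theorem \ref{Thm:HM}(1). For the same reason $n\equiv kb$, so
\[
(k-j)b+2q\equiv0\pmod{p(p-1)q}.
\]
Reducing modulo $q$ shows that $k-j=i(p-1)$ for an integer $i$. Dividing by $q$ then gives $i(p^2-p-1)+2\equiv0$, that is, $i\equiv2$ modulo $p(p-1)$. But $0\leq k-j\leq2p-3$ forces $i\in\{0,1\}$. This proves the claim.

By \eqref{Eqn:Vanish}, $\hat x$ differs from a transfer from the trivial group by a class of filtration greater than $2k$. The same is then true of $x\in\pi_nEO$. Hence $\beta_1x$ has filtration greater than $2k+2$, contradicting Lemma \ref{Lem:Shallow}.
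\end{proof}

\begin{proposition}\label{Prop:Compare}
Suppose that $w(V)=0$.
\begin{enumerate}
\item For every $\iota:C\to S$, the group $\bar\pi_0F(S^{\iota^*V},E)$ is finite.
\item Let $\hat x:BS^V\to\Sph$ extend $x\in\pi_n^s$. If $\delta_\iota(\hat x)=0$ for every nontrivial $\iota:C\to S$, then $x=0$ in $\bar\pi_nE$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C$ act trivially on $BS$ and on $X$. The obstruction to extending $1\in\pi_0E^{hC}$ over a sparse summand lies in $\pi_{-1}F(Y,E)^{hC}$, which vanishes by Lemma \ref{Lem:Sparse}(2). So there is a Thom class $U\in\pi_0F(X,E)^{hC}$ that restricts to $1$.

Each $\iota$ defines a homotopy fixed point $B\iota:BC\to BS$ of the $C$-space $BS$. We write $\iota^!$ for restriction to this point. The class $\iota^!U$ gives an equivalence $F(S^{\iota^*V},E)\simeq F(S^n,E)$ of spectra with $C$-action. Now (1) follows from Theorem \ref{Thm:HM}(3).

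For (2), write the image of $\hat x$ as $U\xi$ with $\xi\in\pi_nF(BS_+,E)^{hC}$. Then $\xi$ restricts to $x$ at the base point, and $\delta_\iota(\hat x)$ is the class of $\iota^!U\cdot\iota^!\xi$. By hypothesis, $\iota^!\xi$ is a transfer for every nontrivial $\iota$.

The group $\mu_{p-1}\subset\Z_p^\times$ acts on $BS^\wedge_p=K(\Z_p,2)$. Put
\[
\xi'=\frac1{p-1}\sum_{\omega\in\mu_{p-1}}\omega^*\xi.
\]
Since $\iota^!\omega^*\xi=(\omega\iota)^!\xi$, the class $\iota^!\xi'$ is also a transfer for nontrivial $\iota$. On the other hand, the averaging idempotent splits off a sparse summand $S^0\vee Y$ of $\Sigma^\infty_+BS$ after $p$-completion. So $\xi'=x+\xi''$ with $\xi''\in\pi_nF(Y,E)^{hC}$. Lemma \ref{Lem:Sparse}(2), applied to the zero representation, shows that $\xi''$ is a transfer. Hence $x=\iota^!\xi'-\iota^!\xi''$ is a transfer.
\end{proof}

\subsection{The Weyl group}\label{SS:Weyl}
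Let $T\subset SU(p)$ be the diagonal torus. Let $K\subset SU(p)$ be the group of order $p$ generated by a cyclic permutation matrix, and let $P=T\rtimes K$.

\begin{proposition}\label{Prop:Weyl}
Let $V$ be a real representation of $P$ on which $T$ acts nontrivially, and let $\iota:C\to K$ be an isomorphism. Suppose that $\bar\pi_0F(S^{\iota^*V},E)$ is finite. Then $\delta_\iota(\hat x)=0$ for every map $\hat x:BP^V\to\Sph$.
\end{proposition}

\begin{proof}
Identify $K$ with $C$ by $\iota$. Let $\tilde T=U(1)^p$, with $C$ permuting the factors cyclically, and let $\tilde P=\tilde T\rtimes C$. Index the coordinates by $\Z/p$ so that $\gamma$ shifts them by one. The map $(t_i)\mapsto(t_i/t_{i+1})$ is an equivariant surjection $\tilde T\to T$, so we may pull $V$ and $\hat x$ back to $\tilde P$.

Each nontrivial weight of $V$ has the form $\chi=\prod t_i^{a_i}$, with $\sum a_i=0$ and the $a_i$ not all zero. Since $p$ is odd, $C$ permutes the pairs $\{\chi,\chi^{-1}\}$ freely. Thus
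\[
V\cong V_0\oplus\Ind_{\tilde T}^{\tilde P}V_1,
\]
where $V_0=V^T$ and $V_1$ is a nonempty sum of such characters.

\emph{Step 1: the coefficients modulo transfers.}
Let $A=F(B\tilde T_+,E)$, with $C$ acting on both $B\tilde T=(\CP^\infty)^p$ and $E$. This is an $\mathbb E_\infty$-ring with $C$-action. So there is a multiplicative norm $N:\pi_0A\to\pi_0A^{hC}$, and $N(a)$ has underlying class $\prod_l\gamma^la$; see \cite{GM97}. Let $z_0\in\pi_0A$ be a coordinate on the zeroth copy of $\CP^\infty$, and put
\[
z_l=\gamma^lz_0,\qquad y=N(z_0).
\]
Then $\pi_0A=E_0[[z_0,\dots,z_{p-1}]]$. The group $C$ permutes the monomials in the $z_l$. The fixed monomials are the underlying classes of the powers of $y$, and the others lie in free orbits.

Let $A_L=F((\CP^L)^p_+,E)$. It follows that $A_L$ is equivariantly the sum of copies of $E$ on $1,y,\dots,y^L$ and copies of $C_+\wedge E$. Also $y^{L+1}=N(z_0^{L+1})=0$ in $\pi_0A_L^{hC}$. Put
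\[
R=\bar\pi_0E,\qquad M=\bar\pi_0F(S^{V_0},E).
\]
Passing to the limit over $L$, we obtain a ring map and a compatible module map
\begin{equation}\label{Eqn:Series}
\pi_0A^{hC}\to R[[y]],\qquad \pi_0F(S^{V_0},A)^{hC}\to M[[y]].
\end{equation}
Taking the constant term corresponds to restricting to the base point of $B\tilde T$. Since $\psi$ commutes with $C$, it acts on everything in \eqref{Eqn:Series}. It acts on $M[[y]]$ by $\sum m_jy^j\mapsto\sum\psi(m_j)\psi(y)^j$, where $\psi(y)\in yR[[y]]$.

The ring $R$ is finite by Theorem \ref{Thm:HM}(3). The map $\pi_0E^{hC}\to E_0\to\kk$ kills transfers, and every element outside its kernel is a unit. So $R$ is local, with nilpotent maximal ideal $\n$ and residue field $\kk'\subset\kk$.

\emph{Step 2: restriction to a curve.}
Define $\epsilon:\pi_0A\to\kk[[z]]$ by reducing modulo $\m$ and sending each $z_l$ to $z$. This map is $C$-invariant and its target has characteristic $p$, so it kills traces. The composite $\pi_0A^{hC}\to\pi_0A\to\kk[[z]]$ therefore factors as
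\[
\pi_0A^{hC}\to R[[y]]\to\kk'[[y]]\hookrightarrow\kk[[z]],\qquad y\mapsto z^p.
\]
It carries $\psi$ to an automorphism $z\mapsto[a](z)$ with $a=(1+p)^{\pm1}$.

A nonconstant series $f\in\kk[[z]]$ is not fixed by any positive power of this automorphism. Indeed, $\kk((z))$ is a finite extension of $\kk((f-f(0)))$, while the automorphism has infinite order. Consequently:
\begin{equation}\label{Eqn:NoInv}
\text{no nonzero element of $y\,\kk'[[y]]$ is fixed by a positive power of $\psi$.}
\end{equation}

Modulo $\m$, the standard coordinate on the $l$-th copy of $\CP^\infty$ is $g^{-l}(z_l)$, with the factors suitably numbered. So $\epsilon$ sends the Euler class of $\chi=\prod t_l^{a_l}$ to the endomorphism $\sum a_lg^{-l}$ of the formal group. The ring generated by $g$ is $\Z[\zeta_p]$, so this endomorphism vanishes only when all the $a_l$ are equal. That does not happen for the weights of $V_1$. If $e_1\in\pi_0A$ denotes the Euler class of $V_1$, we conclude that $\epsilon(e_1)$ is nonzero and divisible by $z$.

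\emph{Step 3: the Adams operation.}
The norm of a Thom class for $V_1$ is an equivariant Thom class $U$ for $\Ind V_1$, namely the composite
\[
B\tilde T^{\Ind V_1}\to\textstyle\bigwedge_CB\tilde T^{V_1}\to\bigwedge_CE\to E.
\]
It identifies $F(B\tilde T^V,E)$ with $F(S^{V_0},A)$. Restricting to the base point, it identifies $\bar\pi_0F(S^{\iota^*V},E)$ with $M$. In particular, $M$ is finite.

The Euler class $e\in\pi_0A^{hC}$ of $U$ has underlying class $\prod_l\gamma^le_1$, so $\epsilon(e)=\epsilon(e_1)^p$. By Step 2, the image $\bar e$ of $e$ in $\kk'[[y]]$ is nonzero and divisible by $y$.

Since $B\tilde P^V=(B\tilde T^V)_{hC}$, the map $\hat x$ and the unit of $E$ give a class in $\pi_0F(B\tilde T^V,E)^{hC}$. Write it as $U\xi$, and regard $\xi$ as an element of $M[[y]]$ by \eqref{Eqn:Series}. The constant term of $\xi$ corresponds to $\delta_\iota(\hat x)$. The pullback of $U\xi$ along the zero section is $e\xi$. This class comes from the sphere spectrum, so it is fixed by $\psi$.

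Suppose that $\xi\neq0$. Choose $i$ maximal such that all coefficients of $\xi$ lie in $\n^iM$. Then $\xi$ has nonzero image in $(\n^iM/\n^{i+1}M)[[y]]$, which is a finite sum of copies of $\kk'[[y]]$. Let $\xi_1$ be a nonzero component. Some positive power of $\psi$ acts trivially on the finite sets $R$ and $M$. That power acts componentwise, and so it fixes the nonzero element $\bar e\,\xi_1\in y\,\kk'[[y]]$. This contradicts \eqref{Eqn:NoInv}. Hence $\xi=0$, and so $\delta_\iota(\hat x)=0$.
\end{proof}

\section{Smooth actions and stable cohomotopy}\label{Sec:Actions}

\subsection{From actions to cohomotopy}
The next lemma is a form of Schultz's obstruction; compare \cite[\S3]{KQW26}.

\begin{lemma}\label{Lem:Borel}
Let a compact Lie group $H$ act smoothly on a homotopy sphere $\Sigma$ of even dimension $n\geq6$, with $p$-primary class $x$. Let $o$ be a fixed point and let $V=T_o\Sigma$. There is a map $\hat x(H,o):BH^V\to\Sph$, defined up to homotopy, with the following properties:
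\begin{enumerate}
\item It extends $\pm x$.
\item It is compatible with restriction to closed subgroups.
\item If $o'$ lies in the same component of $\Sigma^H$ as $o$, then some isomorphism $T_o\Sigma\cong T_{o'}\Sigma$ of representations carries $\hat x(H,o)$ to $\hat x(H,o')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $SF$ be the space of stable self-maps of spheres of degree one. At an odd prime, Sullivan's splittings give $SF\simeq J\times\cok J$ and $F/O\simeq BSO\times\cok J$, and the space $J$ has no homotopy in even degrees \cite[Ch.~5]{MM79}. So there is a map
\[
r:F/O\to\cok J\to SF_{(p)}\simeq\Omega^\infty_0\Sph
\]
whose composite with $SF\to F/O$ induces the identity on $p$-local homotopy groups in even degrees.

Collapse the complement of an invariant disc around $o$ to get an equivariant map $\Sigma\to S^V$ that is a homotopy equivalence. Its Borel construction is a fiber homotopy equivalence of smooth bundles over $BH$. By fiberwise Atiyah duality, the stable spherical fibration underlying the vertical tangent bundle is a fiber homotopy invariant. So the difference of the two vertical tangent bundles has a canonical stable fiber homotopy trivialization. This is the fiberwise normal invariant
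\[
\nu:\Sigma_{hH}\to F/O.
\]
It is natural under change of base, and on a fiber it is the usual normal invariant of $\Sigma$.

Regard $r\nu$ as a stable cohomotopy class. Subtract the pullback of its restriction to the section defined by $o$. The result is a class on the quotient of $\Sigma_{hH}$ by this section, which is equivalent to $BH^V$. This defines $\hat x(H,o)$, and (1) and (2) are clear. For (3), a path from $o$ to $o'$ in $\Sigma^H$ extends to an equivariant ambient isotopy, and the construction is natural for equivariant diffeomorphisms.
\end{proof}

\subsection{From cohomotopy to actions}
The following is Bredon's construction \cite{Bre67}.

\begin{lemma}\label{Lem:Bredon}
Let $V$ be a representation of a compact Lie group $G$ of even dimension $n$, and let $y\in\pi_d^s$ with $d\geq6$ even and $d<n$. Let $f:S^V\to S^d$ be a $G$-invariant map with stable class $[f]\in\pi_{n-d}^s$. Then $\Sigma([f]y)$ admits a smooth $G$-action that is equivariantly homeomorphic to $S^V$.
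\end{lemma}

\begin{proof}
By approximation and averaging, we may take $f$ to be smooth and invariant. Let $D\subset S^d$ be a small disc around a regular value. Then $f^{-1}(D)\cong Q\times D$ equivariantly, where $Q$ is a closed $G$-manifold and $G$ acts trivially on $D$.

Write $\Sigma(y)$ as the twisted sphere of a diffeomorphism $\varphi$ of $\partial D$. Remove $Q\times D$ from $S^V$ and glue it back by $\mathrm{id}\times\varphi$. The result is a smooth $G$-manifold, and coning off $\varphi$ gives an equivariant homeomorphism from it to $S^V$.

This smoothing of $S^n$ is the pullback along $f$ of the smoothing $\Sigma(y)$ of $S^d$. So it is classified by the composite $S^n\to S^d\to Top/O$ \cite{Bre67,HM74}. It therefore has $p$-power order, and its class is $[f]y$.
\end{proof}

To produce invariant maps, we reduce to a maximal torus.

\begin{lemma}\label{Lem:Average}
Let $G$ be a compact connected Lie group with maximal torus $T_G$ and Weyl group $W$, and suppose that $p\nmid|W|$. Let $V$ be a representation of $G$. Then every $p$-local stable map out of $S^V$ that factors through $S^V/T_G$ also factors through $S^V/G$.
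\end{lemma}

\begin{proof}
Let $N_G$ be the normalizer of $T_G$. The cohomology of $G/T_G$ is torsion-free and is rationally the regular representation of $W$. Hence $G/N_G$ is $\F_p$-acyclic. Oliver \cite{Oli76} proved that the orbit space of a smooth action of a compact Lie group on a compact $\F_p$-acyclic manifold is $\F_p$-acyclic. So $N_G\backslash G/H$ is $\F_p$-acyclic for each closed subgroup $H$.

Induction over the equivariant cells of $S^V$ now shows that $S^V/N_G\to S^V/G$ is a mod $p$ homology isomorphism. Thus $H_*(S^V/G;\F_p)$ is the module of $W$-coinvariants of $H_*(S^V/T_G;\F_p)$.

Let $\sigma=|W|^{-1}\sum_{w\in W}w$, an idempotent self-map of $\Sigma^\infty S^V/T_G$. The projection $\pr$ to $\Sigma^\infty S^V/G$ satisfies $\pr\circ\sigma=\pr$, and it restricts to an equivalence on the image of $\sigma$. So there is a stable map $s$ with $s\circ\pr=\sigma$.

Let $\pi:S^V\to S^V/T_G$ be the quotient map. Each $w\in W$ is induced by an element of the connected group $G$, so $w\pi\simeq\pi$. Hence $s\circ\pr\circ\pi\simeq\sigma\pi\simeq\pi$, and $\pi$ itself factors stably through $S^V/G$.
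\end{proof}

\section{The main theorem}\label{Sec:Main}

We keep the notation $T$, $K$, $P$ of Section \ref{SS:Weyl}, and we first record an elementary fact. The elements of order dividing $p$ in $T$ form the vector space
\[
\Lambda=\{v\in\F_p^p:\textstyle\sum v_i=0\}.
\]

\begin{lemma}\label{Lem:Hyperplane}
Let $w:\Lambda\to\F_p$ be a sum of $(p-1)$-st powers of linear forms. If $w$ is invariant under permutations of the coordinates and takes only the values $0$ and $1$, then $w=0$.
\end{lemma}

\begin{proof}
A plane in $\Lambda$ contains $p+1$ lines through the origin, and a linear form is nonzero on either $0$ or $p$ of them. So the values of $w$ on these lines sum to zero in $\F_p$. It follows that $w$ vanishes on exactly one of the lines, or on all of them. Therefore the zero set of $w$ is a subspace of codimension at most one.

Suppose that it is a hyperplane, defined by $\sum a_iv_i=0$. The vector $a$ is determined modulo constant vectors and up to scale. The alternating group $A_p$ is perfect since $p\geq5$. So it acts trivially on the line spanned by $a$ modulo constants. We get $\tau a=a+c_\tau(1,\dots,1)$ for $\tau\in A_p$, where $\tau\mapsto c_\tau$ is a homomorphism and hence zero. Thus $a$ is constant, and the form vanishes on $\Lambda$. This is a contradiction.
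\end{proof}

\begin{proof}[Proof of Theorem \ref{MT:LY}]
Suppose that $p$ divides the order of the Weyl group of some simple factor of $G$. That factor has one of the following types: $A_r$ with $r\geq p-1$; $B_r$, $C_r$ or $D_r$ with $r\geq p$; $E_6$ with $p=5$; or $E_7$ or $E_8$ with $p\in\{5,7\}$. In each case the Dynkin diagram contains $A_{p-1}$. So $SU(p)$ acts nontrivially on $\Sigma$, and hence so does $T$. Let $x$ be the $p$-primary class of $\Sigma$.

We use standard facts about fixed sets from \cite{Bre72}. Since $\Sigma$ has even dimension, $\chi(\Sigma^T)=2$, and so $\chi(\Sigma^P)\equiv2$ modulo $p$. Choose a point $o\in\Sigma^P$ and let $V=T_o\Sigma$. As $\Sigma$ is connected, $T$ acts nontrivially on $V$.

For $v\in SU(p)$ with $v^p=1$, the fixed set $\Sigma^v$ is a mod $p$ homology sphere of even dimension. Let $w(v)\in\F_p$ be half its codimension. This is a class function on such elements. For $v\in\Lambda$ we have
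\[
w(v)=\sum_\chi\chi(v)^{p-1},
\]
where $\chi$ runs over the weights of the nontrivial real irreducible summands of $V|_T$, viewed as linear forms on $\Lambda$.

Each nonzero $v\in\Lambda$ lies in a circle subgroup of $T$. By Lemma \ref{Lem:Borel}, $x$ extends over the Thom spectrum of $V$ for this circle. So Proposition \ref{Prop:Twist} gives $w(v)\in\{0,1\}$. By Lemma \ref{Lem:Hyperplane}, $w$ vanishes on $\Lambda$. Since $K$ is conjugate into $T$, it follows that $w$ vanishes on $K$.

Now choose a circle $S\subset SU(p)$ containing $K$. The component of $\Sigma^K$ containing $o$ is a point or a mod $p$ homology sphere of even dimension. It has nonzero Euler characteristic, so it contains a point $o'$ fixed by $S$. The representation $V'=T_{o'}\Sigma$ of $S$ has $w(V')=0$.

By Lemma \ref{Lem:Borel}, there is an isomorphism $V|_K\cong V'|_K$ under which $\hat x(P,o)$ and $\hat x(S,o')$ have the same restriction to $K$. Let $\iota:C\to K$ be any isomorphism. The group $\bar\pi_0F(S^{\iota^*V},E)$ is finite by Proposition \ref{Prop:Compare}(1). So Proposition \ref{Prop:Weyl} gives $\delta_\iota(\hat x(P,o))=0$, and hence $\delta_\iota(\hat x(S,o'))=0$.

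The nontrivial homomorphisms $C\to S$ are exactly these isomorphisms $\iota$. Proposition \ref{Prop:Compare}(2) therefore shows that $x=0$ in $\bar\pi_nE$. This contradicts Lemma \ref{Lem:Shallow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT:Homotopy}]
Suppose that $\hat x:BSU(p)^V\to\Sph$ extends $x$. Repeat the preceding proof with $w(v)$ equal to half the codimension of $V^v$ in $V$, with $V'=V|_S$, and with the restrictions of $\hat x$ in place of the maps from Lemma \ref{Lem:Borel}.
\end{proof}

\section{Applications}\label{Sec:App}

\subsection{Actions of large classical groups}
Put $m=p(p-1)$, so that $b=2m-2$. The following is a version of Toda's description of $\beta_1$ as a $p$-fold bracket.

\begin{lemma}\label{Lem:Beta}
There is a $p$-local stable map $S^{m\lambda}/U(1)\to S^2$ whose composite with the quotient map from $S^{m\lambda}=S^{2m}$ is $\beta_1$.
\end{lemma}

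\begin{proof}
The quotient map is the suspension of the Hopf map $S^{2m-1}\to\CP^{m-1}$. Define a stable map $\CP^{p-1}\to S^1$ by collapsing to the top cell and applying $\alpha_1$. The obstruction to extending it over the cell of dimension $2j$ lies in $\pi^s_{2j-2}$, which is zero for $p\leq j<m$. So it extends to a map $\phi:\CP^{m-1}\to S^1$.

Suppose that the composite of $\phi$ with the Hopf map is zero. Then $\phi$ extends over $\CP^m$. In the cone of the extension, $P^1$ takes the bottom class to a unit multiple of the suspension of $z^{p-1}$. Also $(P^1)^{p-1}z^{p-1}=\pm(p-1)!\,z^m\neq0$. This contradicts the relation $(P^1)^p=0$. Hence the composite generates $\pi_b^s$, and we may rescale $\phi$ to make it $\beta_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT:Exist}]
The group $G$ has rank $r=t(p-1)$, and its Weyl group has order prime to $p$. Let $n=d+rb$. For each factor $SO(2p-1)$ take $m$ copies of its standard representation, and for each factor $Sp(p-1)$ take $m/2$ copies. The sum of these representations has dimension at most $2rm+tm$. Moreover,
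\[
n-2rm-tm=d-2r-tm\geq t\,(b-2(p-1)-m)=tp(p-3)>0.
\]
Adding trivial summands, we get a faithful $n$-dimensional representation $V=\R\oplus V'$ of $G$.

Let $\lambda_1,\dots,\lambda_r$ be the standard characters of the maximal torus $T_G=U(1)^r$. Then
\[
V'|_{T_G}\cong\R^{d-1-2r}\oplus m\lambda_1\oplus\dots\oplus m\lambda_r.
\]
So $S^{V'}/T_G$ is the smash product of $S^{d-1-2r}$ with $r$ copies of $S^{m\lambda}/U(1)$. By Lemma \ref{Lem:Beta}, the stable map $\beta_1^r:S^{V'}\to S^{d-1}$ factors through $S^{V'}/T_G$. By Lemma \ref{Lem:Average}, it factors through a $p$-local stable map
\[
f_0:S^{V'}/G\to S^{d-1}.
\]

We now desuspend $f_0$. Since $d$ is even, Serre's theorem on the double suspension says that $S^{d-1}\to QS^{d-1}$ is $p$-locally $(pd-3)$-connected \cite[\S1.5]{Rav86}. The orbit space $S^{V'}/G$ is a finite complex. As $tb\leq d$, its dimension is at most
\[
n-1-r=d+(p-1)tb-1-r\leq pd-3.
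\]
So $f_0$ is represented by a map of spaces $S^{V'}/G\to S^{d-1}_{(p)}$. By compactness, this map factors through a finite stage of the telescope defining $S^{d-1}_{(p)}$.

After suspending once, we have a $G$-invariant map $f:S^V\to S^d$ whose $p$-local stable class is $u\beta_1^r$, for some integer $u$ prime to $p$. Apply Lemma \ref{Lem:Bredon} to $f$ and $u^{-1}y$. The resulting action is effective because $V$ is faithful.
\end{proof}

\subsection{Consequences for transformation groups}

\begin{proof}[Proof of Theorem \ref{MT:App}]
Let $p\leq k\leq2p-3$. The class $\beta_1^k$ is shallow, so Theorem \ref{MT:LY} gives the necessity in (1). Theorem \ref{MT:Exist}, with $t=1$ and $y=\beta_1^{k-p+1}$, shows that $Sp(p-1)$ and $SO(2p-1)$ act effectively on $\Sigma(\beta_1^k)$.

The classical simple Lie algebras whose Weyl groups have order prime to $p$ are $\mathfrak{su}(r)$ and $\mathfrak{sp}(r)$ with $r\leq p-1$, and $\mathfrak{so}(r)$ with $r\leq2p-1$. Each is the Lie algebra of a closed subgroup of $Sp(p-1)$ or $SO(2p-1)$. Each exceptional simple Lie algebra is the Lie algebra of a closed subgroup of $SO(248)$, and $SO(248)\subset SO(2p-1)$ when $p\geq127$. This proves (1).

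By the list at the start of the proof of Theorem \ref{MT:LY}, every simple group whose Weyl group has order prime to $p$ has rank at most $p-1$. The group $Sp(p-1)$ attains this rank, which proves (2).

For (3), apply Theorem \ref{MT:Exist} with $t=p-2$ and $y=\beta_1^{p-2}$. The class $\beta_1^{p(p-2)}$ is nonzero by Theorem \ref{Thm:HM}, because $p(p-2)\leq(p-1)^2$. So the sphere is very exotic. Its dimension is
\[
n=p(p-2)(2p^2-2p-2)\sim2p^4.
\]
The group $Sp(p-1)^{p-2}$ has dimension $(p-2)(p-1)(2p-1)\sim2p^3$ and rank $(p-2)(p-1)\sim p^2$.
\end{proof}

\end{document}
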